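\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rr}{range}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bi}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
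\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\title{$\SL(n,\Z)$ and the automorphism group of a shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cyr, Franks, Kra and Petite used distortion to show that, for $n\ge3$, an action
of $\SL(n,\Z)$ by automorphisms of a zero entropy subshift factors through a finite
group. We remove the entropy hypothesis for all $n\ge4$: every homomorphism from a
finite index subgroup of $\SL(n,\Z)$ to the automorphism group of any
one-dimensional subshift has finite image. In particular, $\SL(4,\Z)$ is not a
group of one-dimensional reversible cellular automata. The case $n=3$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

A subshift $(X,\sigma)$ consists of a closed, shift invariant set $X$ of bi-infinite
sequences over a finite alphabet $\Sigma$, together with the left shift $\sigma$.
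Its automorphism group $\Aut(X)$ is the centralizer of $\sigma$ among the
homeomorphisms of $X$. Already for a full shift, this group contains all finite
groups, free groups, and much else (see~\cite{H,BLR,KR}). Most of the known
restrictions on its subgroups require some hypothesis on $X$, such as density of
periodic points or slow growth of the number of words.

Cyr, Franks, Kra and Petite~\cite{CFKP} found a restriction coming from distortion.
If $\phi\in\Aut(X)$ has infinite order and $\phi^j$ has word length $O(\log j)$ in
some finitely generated subgroup, then $X$ has positive entropy. They deduced that
when the entropy is zero and $n\ge3$, every homomorphism $\SL(n,\Z)\to\Aut(X)$ has
finite image~\cite[Theorem 3.8 and Corollary 3.10]{CFKP}, and they asked whether
such groups embed when the entropy is positive~\cite[Question 5.3]{CFKP}. Since
then, Schmieding~\cite{Sch} has constrained the action of distorted automorphisms on
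dimension groups, and Callard and Salo~\cite{CS} have built an automorphism of a
full shift, of infinite order, whose powers have word length $O(\log^4j)$. We know
of no published answer to the question for $\SL(n,\Z)$ with $n\ge3$, even for a
full shift.

We answer it for all $n\ge4$. \emph{For every subshift $X$, every homomorphism from
a finite index subgroup of $\SL(n,\Z)$, $n\ge4$, to $\Aut(X)$ has finite image}
(Theorem~\ref{thm:main}). Nothing is assumed about the entropy or the dynamics of
$X$. The same conclusion follows for many other arithmetic groups
(Corollary~\ref{cor:main}).

To prove this, we measure the rate $\lambda$ at which the range of the automorphisms
grows along a typical orbit of a diagonal flow on the space of lattices. Other
orbits are no faster, apart from a term controlled by their deepest excursion into
the cusp (Section~\ref{sec:speed}). If $\lambda>0$, two incompatible things happen.
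On the one hand, mixing prevents any positive amount of entropy from traveling along
$X$ at speed $\lambda$ (Section~\ref{sec:entropy}). On the other hand, the first
disagreement between some pairs of sequences does travel at speed $\lambda$.
Averaging its position over the centralizer of the flow gives a real number whose
digits travel with it, and by property (T) these digits have positive density
(Section~\ref{sec:fronts}). Thus $\lambda=0$. A counting argument then gives a
unipotent matrix to which the method of~\cite{CFKP} applies
(Section~\ref{sec:main}).

Several ideas come from elsewhere. Suspending the action, maximizing an exponent
and averaging along a centralizer is the strategy of Brown, Fisher and Hurtado for
Zimmer's conjecture~\cite{BFH1,BFH2}. The use of quantitative nondivergence, and of
positive density sets of unipotents, also follows~\cite{BFH2}. They obtain a
contradiction from cocycle superrigidity, which is unavailable here because there
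is no derivative. Lemma~\ref{lem:invariance} is a symbolic relative of the entropy
criteria for invariance in~\cite{MT,BRW}. Speeds of propagation for cellular
automata, and their relation to entropy, go back to Milnor~\cite{Mil} and
Shereshevsky~\cite{She}.

Our proof does not reach $\SL(3,\Z)$. The last section explains why and lists some
questions.

\section{Background on shifts and lattices}

\subsection{Subshifts and automorphisms}

We use the convention $(\sigma x)[i]=x[i+1]$, and write $x[u,v]$ and $x(-\infty,v]$
for the restrictions of $x$ to the integers in these intervals. For
$\phi\in\Aut(X)$, let $\rr(\phi)$ be the least $R\ge0$ such that $x[-R,R]$
determines $\phi(x)[0]$. The range is finite~\cite{H} and subadditive under
composition. The following is the core of~\cite[Theorem 3.8]{CFKP}.

\begin{lemma}\label{lem:MH}
If $\rr(\phi^j)\le R$ for $0\le j<J$ and $|\Sigma|^{2R+1}\le J$, then $\phi$ has
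finite order.
\end{lemma}

\begin{proof}
The sequences $j\mapsto\phi^j(x)[0]$ contain at most $J$ words of length $J$ in
total. By the Morse--Hedlund theorem~\cite{MH}, each has period at most $J$, and so
$\phi^{J!}$ is the identity.
\end{proof}

\subsection{The space of lattices}\label{sec:lattices}

Fix $n\ge4$, let $G=\SL(n,\R)$ and $\Gamma=\SL(n,\Z)$, and let $m$ be the invariant
probability measure on the space $G/\Gamma$ of lattices $g\Z^n$. We write $g$ for
$g\Gamma$ in expressions that depend only on the coset. Let $d$ be a right
invariant Riemannian metric on $G$ and put $|h|=d(\Id,h)$, so that $1+|h|$ is
comparable to $1+\log\|h\|$. The \emph{depth} $D(g)=d(g,\Gamma)$ is proper and
integrable on $G/\Gamma$. Choose a point $[g]\in\Gamma$ nearest to $g$, measurably
and with $[g\gamma]=[g]\gamma$. Then
\[
\alpha(h,g)=[hg][g]^{-1}
\]
is a cocycle $G\times G/\Gamma\to\Gamma$. Let $E_{ij}$ denote the matrix units and
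set
\[
\ba=\pm\tfrac1n\diag(1,\dots,1,1-n),\qquad a_t=\exp(t\ba).
\]
Either sign is allowed until we specify one. The flow $a_t$ commutes with the upper
left copy $M$ of $\SL(n-1,\R)$. We use the following results.

\begin{enumerate}
\item[(a)] The word length of $\gamma\in\Gamma$ is at most a constant multiple of
$|\gamma|$~\cite{LMR}.

\item[(b)] The action of $G$ on $(G/\Gamma,m)$ is mixing~\cite{HM}. Moreover, let
$\psi$ be a smooth compactly supported probability density on $G$, and write
$\psi*f(\omega)=\int\psi(h)f(h\omega)\,dh$. There is a function $\xi(s)$, tending to
$0$ as $s\to\infty$ and depending only on $\psi$, such that for every ergodic
probability preserving action of $G$ and all real $f,f'\in L^2$,
\[
\Big|\int(\psi*f)\cdot(\psi*f')\circ a_s-\int f\int f'\Big|
\le\xi(s)\|f\|_2\|f'\|_2 .
\]
This follows from the uniform decay of matrix coefficients of smooth vectors;
see~\cite{Cow} and~\cite[Section 3]{KS}.

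\item[(c)] Let $E$ be nilpotent. If $g^{-1}Eg$ lies in no proper subalgebra of
$\mathfrak{sl}(n,\R)$ defined over $\Q$, then the orbit $\exp(sE)g\Gamma$, $s\ge0$,
is equidistributed for $m$~\cite{Rat,Shah}.

\item[(d)] For each $q$ and $\eta>0$ there is a compact set $K\subset G/\Gamma$ with
the following property. Let $B\subset\R^q$ be a ball and $h\colon\R^q\to G$ a
polynomial map of degree at most $q$. If $\sup_{y\in B}\|h(y)v\|\ge1$ for all nonzero
$v\in\bigwedge^i\Z^n$, $1\le i<n$, then $h(y)\Gamma\in K$ for a proportion at least
$1-\eta$ of the $y\in B$~\cite[Theorem 5.2]{KM}.

\item[(e)] The group $M$ has property (T). Hence every continuous cocycle of $M$
with values in a unitary representation is a coboundary. Also, there are a compactly
supported probability measure $\varrho$ on $M$ and $\vartheta\in(0,1)$ such that
averaging over $\varrho$ has norm at most $\vartheta$ in every unitary
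representation without invariant vectors~\cite{BHV}.

\item[(f)] The group $\Gamma$ is perfect, and its infinite normal subgroups have
finite index~\cite{Mar}.
\end{enumerate}

\subsection{Invariant information}

We write $H(\cdot\mid\cdot)$ for conditional entropy and $I(\cdot\,;\cdot\mid\cdot)$
for conditional mutual information. We need the standard fact that a stationary
process reveals information about invariant sets at a sublinear rate.

\begin{lemma}\label{lem:zero}
Let $T$ be an invertible probability preserving transformation and $\cJ$ its
$\sigma$-algebra of invariant sets. Let $\cC$ be a $\sigma$-algebra and
$\cC_j=T^{-j}\cC$. Suppose that $\cC_0\vee\cC_1=\cC_0\vee Q$ for a countable
partition $Q$ with $H(Q\mid\cC_0)<\infty$. Then
$I(\cJ;\cC_1\vee\dots\vee\cC_k\mid\cC_0)=o(k)$.
\end{lemma}

\begin{proof}
Put $\cA_j=\cC_{-j}\vee\dots\vee\cC_0$ and $\cA=\bigvee_j\cA_j$. By the chain rule
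and invariance, the quantity is the sum over $0\le j<k$ of
$H(Q\mid\cA_j)-H(Q\mid\cA_j\vee\cJ)$. By martingale convergence, these terms tend to
$I(\cJ;Q\mid\cA)$. If $f$ is bounded and invariant, then
$\E[f\mid T^{-1}\cA]=\E[f\mid\cA]\circ T$ has the same $L^2$ norm as $\E[f\mid\cA]$.
Since $T^{-1}\cA=\cA\vee Q$ contains $\cA$, the two functions are equal. Thus
$I(\cJ;Q\mid\cA)=0$.
\end{proof}

\section{The speed of an action}\label{sec:speed}

Through Section~\ref{sec:fronts}, we fix an action of $\Gamma$ by automorphisms of
an infinite subshift $X\subset\Sigma^\Z$, and put $\beta=\log|\Sigma|$. The
constants $C,C_0,C_1,\dots$ depend only on the action unless otherwise stated.

\subsection{Definition of the speed}

Let $L(\gamma)$ be the larger of the ranges of $\gamma$ and $\gamma^{-1}$. This
function is subadditive, and by (a) we can fix $C_0>0$ with
$L(\gamma)\le C_0|\gamma|$. Define $\ell(g,g')$ to be the smaller of $C_0d(g,g')$
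and
\[
\inf_{\gamma,\gamma'\in\Gamma}
\big(C_0d(g,\gamma)+L(\gamma'\gamma^{-1})+C_0d(\gamma',g')\big).
\]
Then $\ell$ is a continuous pseudometric on $G$, invariant under right translation
by $\Gamma$, with $\ell(\gamma,\gamma')=L(\gamma'\gamma^{-1})$. In particular,
\begin{equation}\label{eq:L}
\big|L(\alpha(h,g))-\ell(g,hg)\big|\le C_0\big(D(g)+D(hg)\big),
\qquad \ell(g,hg)\le C_0|h|.
\end{equation}
Put $\ell_t(g)=\ell(g,a_tg)$. For a flow invariant probability measure $m'$ on
$G/\Gamma$, let
\[
\lambda(m')=\lim_{t\to\infty}\frac1t\int\ell_t\,dm'=\inf_{t>0}\frac1t\int\ell_t\,dm'.
\]
The \emph{speed} of the action is $\lambda=\lambda(m)$. It is unchanged if we
reverse the sign of $\ba$, or reflect $X$ by $i\mapsto-i$. By~\eqref{eq:L} and
Kingman's theorem,
\begin{equation}\label{eq:kingman}
L(\alpha(a_t,\cdot))/t\to\lambda\quad\text{in }L^1(m)
\end{equation}
as $t\to\infty$ through the integers.

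\subsection{Bounds along atypical orbits}

\begin{lemma}\label{lem:measures}
Every flow invariant probability measure $m'$ on $G/\Gamma$ satisfies
$\lambda(m')\le\lambda$.
\end{lemma}

\begin{proof}
Let $u_s=\Id+sE_{12}\in M$. Suppose that $u_shg\Gamma$ fails to equidistribute for a
set of $h\in M$ of positive Haar measure. There are only countably many subalgebras
defined over $\Q$. So by (c), a single proper one $\mathfrak s$ contains
$(hg)^{-1}E_{12}hg$ for a set of $h$ of positive measure, and by analyticity for all
$h\in M$. Hence $g\mathfrak sg^{-1}$ contains the simple Lie algebra $\mathfrak m$ of
$M$.

Write $\mathfrak{sl}(n,\R)=\mathfrak m\oplus\R\ba\oplus\mathfrak n^+\oplus\mathfrak n^-$,
where $\mathfrak n^\pm$ are the off-diagonal parts of the last column and row. The
summands are pairwise nonisomorphic irreducible $\mathfrak m$-modules, and
$\mathfrak n^\pm$ together generate $\mathfrak{sl}(n,\R)$. So
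$g[\mathfrak s,\mathfrak s]g^{-1}$ equals $\mathfrak m$ or
$\mathfrak m\oplus\mathfrak n^\pm$. Its kernel in $\R^n$, or in the dual space, is the
last coordinate axis. As $[\mathfrak s,\mathfrak s]$ is defined over $\Q$, the lattice
$g\Z^n$ or its dual has a nonzero vector on that axis. Then $a_tg\Gamma$ diverges in
one time direction. By Poincar\'e recurrence, such $g$ form an $m'$-null set.

By Fubini's theorem, there is $h\in M$ such that $u_shg\Gamma$ equidistributes for
$m'$-almost every $g$. So $m_S=\frac1S\int_0^S(u_sh)m'\,ds$ converges weakly to $m$.
For $h'\in M$ we have $|\ell_t(h'g)-\ell_t(g)|\le2C_0|h'|$, and therefore
$\lambda(m')=\lambda(m_S)\le\frac1t\int\ell_t\,dm_S$. Let $S\to\infty$ and then
$t\to\infty$.
\end{proof}

In the next two lemmas it is essential that $C$ and $\kappa$ do not depend on $\eps$.

\begin{lemma}\label{lem:depth}
There is $C$ such that, for each $\eps>0$, there is $C_\eps$ with
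\[
\ell_t(g)\le(\lambda+\eps)t+C\max_{0\le u\le t}D(a_ug)+C_\eps
\quad\text{for all $g\in G$ and $t\ge0$.}
\]
\end{lemma}

\begin{proof}
Put $R=1+\max_{0\le u\le t}D(a_ug)$. For $0\le u\le t$ and $1\le i<n$, every nonzero
$v\in\bigwedge^i(a_ug\Z^n)$ has norm at least $e^{-C_1R}$. Write $v=v_0+v_1$, where
$v_0$ is fixed by $M$ and $v_1$ lies in the invariant complement. The vector $v_0$
vanishes unless $i=1$ or $i=n-1$, and then it is an eigenvector of $\ba$ with
eigenvalue $\pm(n-1)/n$. Let $C_2=2C_1+2$, and suppose that
$C_2R\le u\le t-C_2R$ and $\|v\|<1$. Flowing for time $C_2R$ in the direction that
contracts $v_0$ gives
\[
e^{-C_1R}\le e^{-(C_1+1)R}+e^{C_2R}\|v_1\|.
\]
So $\|v_1\|\ge e^{-C_3R}$.

Let $h(y)\in M$ be the product, in a fixed order, of the matrices
$\Id+y_{jk}E_{jk}$ with $j\ne k$ and $j,k<n$. Such a matrix sends $v$ to
$v+y_{jk}E_{jk}v$, and $\max_{j,k}\|E_{jk}v\|$ is at least a constant multiple of
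$\|v_1\|$. Hence there is $C_4$ such that $y\mapsto h(y)a_ug$ satisfies the
hypothesis of (d) on the ball $B$ of radius $e^{C_4R}$ about $0$, for every
$u\in[C_2R,t-C_2R]$. On $B$ we have $|h(y)|\le C_5R$. Put $t'=t-2C_2R$ and
$g'=a_{C_2R}g$. For a suitable $C$, we have $\ell_t(g)\le CR$ if $t'\le0$, and
otherwise
\[
\ell_t(g)\le\ell_{t'}(h(y)g')+CR\quad\text{for all }y\in B.
\]

If the lemma fails for this $C$ and some $\eps$, we obtain data $g'_k,t'_k,B_k$ as
above with $\ell_{t'_k}(h(y)g'_k)\ge(\lambda+\eps)t'_k+k$ for all $y\in B_k$. In
particular $t'_k\to\infty$. Let $m_k$ be the law of $a_uh(y)g'_k\Gamma$, with
$u\in[0,t'_k]$ and $y\in B_k$ uniform. By (d) the $m_k$ are tight, so some
subsequence converges to a flow invariant probability measure $m'$. For fixed $s>0$,
subadditivity gives
\[
\ell_{t}(g)\le\frac1s\int_0^{t}\ell_s(a_ug)\,du+O(s)
\]
for all $t$ and $g$. Hence $\frac1s\int\ell_s\,dm'\ge\lambda+\eps$ for all $s$,
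contradicting Lemma~\ref{lem:measures}.
\end{proof}

We extend this bound to curves that nearly follow the flow. A \emph{path} is a curve
$g(t)=P(t)g(0)$, $0\le t\le T$, where $P(0)=\Id$ and $P'=(\ba+w)P$ for a piecewise
continuous, traceless $w(t)$ of operator norm at most $1/10$. Given
$\eps,\theta,\kappa>0$, its \emph{cost} is
\[
\int_0^T\big(\lambda+\eps+\kappa\|w(t)\|+\kappa\one_{\{D(g(t))\ge\theta\}}\big)\,dt.
\]

\begin{lemma}\label{lem:paths}
There is $\kappa$ such that, for all $\eps,\theta>0$, there is $C_{\eps,\theta}$ for
which every path satisfies
$\ell(g(0),g(T))\le{\rm cost}+\kappa D(g(0))+C_{\eps,\theta}$.
\end{lemma}

\begin{proof}
Let $J=\int_0^T\|w\|\,dt$, and let $J'$ be the time spent at depth at least $\theta$.
Using $\R^n=\R^{n-1}\oplus\R$, write $w=(w_{ij})$ in blocks and
$\ba=\diag(b_1\Id,b_2)$, so that $b_1-b_2=\pm1$. Consider the following equations
for a row $z$ and a column $y$:
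\begin{align*}
z'&=(b_2-b_1)z+w_{21}+w_{22}z-z(w_{11}+w_{12}z),\\
y'&=(b_1-b_2)y+w_{12}+w_{11}y-y(w_{22}+w_{21}y).
\end{align*}
On the sphere of radius $1/2$, the terms involving $w$ have total norm less than
$1/2$. So each equation preserves the ball of radius $1/2$ in one time direction,
and has a solution in that ball on $[0,T]$. Set
\[
p=\begin{pmatrix}\Id&y\\z&1\end{pmatrix},\qquad
w_0=\diag(w_{11}+w_{12}z,\;w_{22}+w_{21}y).
\]
The equations say that $(\ba+w)p-p'=p(\ba+w_0)$. Since $w_0$ commutes with $\ba$, we
get $P(t)=p(t)b(t)a_tp(0)^{-1}$, where $b'=w_0b$ and $b(0)=\Id$. Here
$\|b(t)\|\le e^{2J}$ and $\|p-\Id\|\le1/2$. If $g_1\in G$ is the positive multiple of
$p(0)^{-1}g(0)$ with determinant one, it follows that
\[
d(g(t),a_tg_1)\le C(1+J)\quad\text{for }0\le t\le T.
\]
Paths have bounded velocity, so $D(g(t))\le\theta+D(g(0))+CJ'$. Thus
\[
\max_{0\le t\le T}D(a_tg_1)\le\theta+D(g(0))+C(1+J+J').
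\]
Now apply Lemma~\ref{lem:depth} to $g_1$ and use $\ell\le C_0d$ at the two endpoints.
\end{proof}

We fix such a $\kappa$ from now on.

\section{Entropy near the maximal speed}\label{sec:entropy}

\subsection{Suspensions and invariant measures}\label{sec:susp}

If $\Gamma$ acts continuously on a compact metric space $Z$, then $G$ acts on
$\Omega_Z=G/\Gamma\times Z$ by $h(g,z)=(hg,\alpha(h,g)z)$. Let $\cM(Z)$ be the set
of probability measures on $\Omega_Z$ that project to $m$, with the weak topology
defined by the test functions in $L^1(m;C(Z))$. This set is compact, metrizable and
convex, and $G$ acts on it by affine homeomorphisms. The $G$-invariant elements are
the measures $m\times\mu$ with $\mu$ invariant under $\Gamma$, and $m\times\mu$ is
ergodic if $\mu$ is.

Suppose also that $Z$ has \emph{windows}. By this we mean an increasing sequence of
finite clopen partitions $W_k$, separating points, such that $W_{k+2L(\gamma)}(z)$
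determines $W_k(\gamma z)$. For $Z=X$ we take $W_k(x)=x[-k,k]$.

\begin{lemma}\label{lem:invariance}
Let $u_s=\Id+sE_{ij}$ with $i\ne j$. Let $\nu\in\cM(Z)$ be invariant under a
diagonal matrix $b$ with $bu_sb^{-1}=u_{2s}$. Choose $U$ uniformly in $[0,1]$, and
then choose $\omega=(g,z)$ with law $u_{-U}\nu$. If $I(U;W_k(z)\mid g)=o(k)$, then
$\nu$ is invariant under every $u_s$.
\end{lemma}

\begin{proof}
Fix integers $q,w\ge1$. For $l\ge0$, put $U_l=\lfloor2^{ql}U\rfloor$,
$h_l=u_{U_l}b^{ql}$ and $(g_l,z_l)=h_l\omega$. Given $U$, the point $h_l\omega$ has
law $u_{-\{2^{ql}U\}}\nu$, where braces denote the fractional part. So
$(\{2^{ql}U\},h_l\omega)$ is independent of $U_l$ and has the same law as
$(U,\omega)$. It follows that
\[
I(U_{l+1};W_w(z_l)\mid g,U_l)=I(U_1;W_w(z)\mid g)=:c.
\]
We have $|h_l|\le C'(l+1)$, with $C'$ depending on $b$ and $q$. By~\eqref{eq:L},
$W_w(z_l)$ is determined by $g$, $U_l$ and $W_k(z)$ provided that
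\[
w+2C_0\big(|h_l|+D(g)+D(g_l)\big)\le k.
\]
Both $g$ and $g_l$ have law $m$. So there is $c'>0$ such that this condition, which
depends only on $(g,U_l)$, holds with probability $1-o(1)$, uniformly in
$l\le c'k$. Given $U_l$, the variable $U_{l+1}$ takes $2^q$ values. Hence
$I(U_{l+1};W_k(z)\mid g,U_l)\ge c-o(1)$ for these $l$, and the chain rule gives
\[
I(U;W_k(z)\mid g)\ge c'k\,(c-o(1)).
\]
Thus $c=0$ for all $q$ and $w$. As $g$ is independent of $U$, so is $\omega$. This
means that $u_{-s}\nu$ is constant for almost every $s\in[0,1]$, and the lemma
follows.
\end{proof}

\begin{cor}\label{cor:bulk}
If $\nu\in\cM(X)$ is invariant under the flow $a_t$ and under
$(g,x)\mapsto(g,\sigma x)$, then $\nu=m\times\mu$ for a $\Gamma$-invariant $\mu$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:invariance} to $E_{in}$ and $E_{ni}$ for $i<n$, with
$b=a_{\pm\log2}$. The law of $(U,g,x)$ is invariant under shifting $x$. So the
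hypothesis follows from Lemma~\ref{lem:zero}, with $\cC$ generated by $g$ and $x[0]$.
These root subgroups generate $G$.
\end{proof}

\subsection{A filtration adapted to the speed}

For the rest of this section, assume that $\lambda>0$. In this subsection $\mu$ is
an ergodic $\Gamma$-invariant probability measure on $X$, and $\eps\in(0,\lambda]$
and $\theta>0$ are parameters.

For $g\in G$ and $r\in\R$, let $\cF_r(g)$ be the $\sigma$-algebra on $X$ generated by
$([g]x)(-\infty,r]$. For $\gamma\in\Gamma$, let $\pi(g,\gamma)$ be the infimum, over
all paths starting at $g$, of the cost plus $C_0d(g(T),\gamma)$. It is upper
semicontinuous in $g$. Define
\[
\cG_r(g)=\text{the $\sigma$-algebra generated by the $(\gamma x)[i]$ with
$i+\pi(g,\gamma)\le r$.}
\]
Concatenating paths shows that
\begin{equation}\label{eq:mono}
\cG_{r-c}(g')\subset\cG_r(g)\quad\text{if there is a path from $g$ to $g'$ of cost
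at most $c$.}
\end{equation}
Put $R(g)=(C_0+\kappa)D(g)+C_{\eps,\theta}$. We have $\pi(g,[g])\le C_0D(g)$, and
Lemma~\ref{lem:paths} gives $L(\gamma[g]^{-1})\le\pi(g,\gamma)+R(g)$. Therefore
\begin{equation}\label{eq:sandwich}
\cF_{r-R(g)}(g)\subset\cG_r(g)\subset\cF_{r+R(g)}(g).
\end{equation}

Call a countably generated $\sigma$-algebra a \emph{cut} if it lies between
$\cF_{-N}(\Id)$ and $\cF_N(\Id)$ for some $N$. All the $\sigma$-algebras above are
cuts. Conditionally on $\cF_{-N}(\Id)$, cuts are finite partitions, so we may compute
with them as on a finite probability space. For cuts $\cP$ and $\cA$, let
$\bi(\cP\mid\cA)(x)$ be minus the logarithm of the conditional probability, given
$\cA$, of the $\cP$-atom of $x$. It increases with $\cP$. When $\cA\subset\cP$, it also
increases as $\cA$ decreases.

Define
\[
V(\cA)=H_\mu\big(\cA\mid\cF_{-N}(\Id)\big)-H_\mu\big(\cF_0(\Id)\mid\cF_{-N}(\Id)\big),
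\]
which is independent of $N$ once $N$ is large. For $\cA\subset\cP$ we have
$H_\mu(\cP\mid\cA)=V(\cP)-V(\cA)$. Since $\mu$ is invariant, it follows that
$V(\gamma^{-1}\cA)-V(\cA)$ does not depend on $\cA$. This difference is then a
homomorphism $\Gamma\to\R$, and it vanishes by (f). Hence $V(g,r):=V(\cG_r(g))$
depends only on $g\Gamma$ and $r$. By~\eqref{eq:sandwich} it is integrable in $g$,
and
\begin{equation}\label{eq:slope}
0\le V(g,r')-V(g,r)\le\beta\big(r'-r+2R(g)+1\big)\quad\text{for }r\le r'.
\end{equation}
Set $\overline V(r)=\int V(g,r)\,dm(g)$ and $\kappa'=2\lambda+2\kappa+1$. For
$0<\delta<1$, let
\[
\Delta(r)=\overline V(r+\kappa'\delta)-\overline V(r-\kappa'\delta).
\]

By~\eqref{eq:mono}, following the flow in the compact part at speed $\lambda+\eps$
reveals no information. The next lemma says that falling behind by $\delta$ reveals
much less than $\delta$. The reason is that the information in a short interval of
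levels is concentrated on a rare event, and mixing makes the rare events at the two
ends of a long orbit segment nearly independent.

\begin{lemma}\label{lem:step}
Given $K,\eta>0$, there are $\delta\in(0,1)$ and $S>0$, independent of $\mu$, $\eps$
and $\theta$, with the following property. Let $s\ge S$ and
$r'=r-(\lambda+\eps)s+\delta$, and suppose that $\Delta(r),\Delta(r')\le K\delta$.
Let $\Omega_0\subset G/\Gamma$ be a measurable set on which $D(a_ug)<\theta$ for
$0\le u\le s$. Then
\[
\int_{\Omega_0}H_\mu\big(\cG_{r'}(a_sg)\mid\cG_r(g)\big)\,dm(g)\le\eta\delta.
\]
\end{lemma}

\begin{proof}
For small traceless $Y$, the curve $\exp(tY)a_tg$, $0\le t\le\delta$, is a path. Every
path of duration $\delta$ costs at most $(\kappa'-1)\delta$. So there is a
neighborhood $\cO$ of $\Id$, depending only on $\delta$, such that for $h\in\cO$,
\[
\cG_{r-\kappa'\delta}(a_\delta hg)\subset\cG_{r-\delta}(g)\subset\cG_{r+\delta}(g)
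\subset\cG_{r+\kappa'\delta}(a_{-\delta}hg).
\]
Define
\[
f_r=\bi\big(\cG_{r+\delta}(g)\mid\cG_{r-\delta}(g)\big)(x),\qquad
F_r=\bi\big(\cG_{r+\kappa'\delta}(a_{-\delta}g)\mid\cG_{r-\kappa'\delta}(a_\delta g)\big)(x).
\]
These are functions of the point $\omega=(g\Gamma,[g]x)$ of $(\Omega_X,m\times\mu)$,
and
\begin{equation}\label{eq:smooth}
f_r(\omega)\le F_r(h\omega)\quad(h\in\cO),\qquad \int f_r\le\int F_r=\Delta(r).
\end{equation}

For $g\in\Omega_0$, put $\cA=\cG_{r'-\delta}(a_sg)$, $\cP=\cG_{r'}(a_sg)$ and
$\cB=\cG_r(g)$. By~\eqref{eq:mono}, $\cA\subset\cB$ and $\cP\subset\cG_{r+\delta}(g)$.
Thus $j=\bi(\cP\mid\cB)$ and $i=\bi(\cP\mid\cA)$ satisfy
\[
j\le f_r(\omega),\qquad i\le f_{r'}(a_s\omega).
\]
Below, $\E$ denotes integration over $g\in\Omega_0$ and $x\in X$, and we must bound
$\E j$. Note that $\E i\le K\delta$. If $P\subset A$ are atoms of $\cP$ and $\cA$, then
the mean of $e^j$ on $P$ is a sum of terms $\mu(B)/\mu(P)$ over distinct atoms
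$B\subset A$ of $\cB$, where $\mu$ stands for the conditional measure. Hence
\begin{equation}\label{eq:exp}
\E[e^j\mid\cP]\le e^i.
\end{equation}

Fix $\tau\in(0,1/2)$. In each atom of $\cA$, at most one atom of $\cP$ has $i\le\tau$.
If its conditional probability is $1-q$, then $q\le\tau$, and it contributes at most
$q$ to the conditional entropy. The other atoms contribute at least $q\log(1/\tau)$.
Together with~\eqref{eq:exp} and Jensen's inequality, this gives
\[
\E[j;\,i\le\tau]\le\E[i;\,i\le\tau]\le\frac{K\delta}{\log(1/\tau)}.
\]

On $\{i>\tau\}$, inequality~\eqref{eq:exp} gives
$\E[j^2\mid\cP]\le2i^2+4\le C_\tau i^2$. For any $N>0$ we have
$j\le\sqrt{Nij}+j^2/(Ni)$, and so
\[
\E[j;\,i>\tau]\le\sqrt N\,\E\big[\sqrt{ij};\,i>\tau\big]+C_\tau K\delta/N.
\]
Choose $\psi$ as in (b), supported in $\cO$, and let
$F=\sqrt{F_{r'}}\,\one_{\{F_{r'}>\tau\}}$. By~\eqref{eq:smooth},
\[
\sqrt j\le\psi*\sqrt{F_r},\qquad \sqrt i\,\one_{\{i>\tau\}}\le(\psi*F)\circ a_s.
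\]
Both $\sqrt{F_r}$ and $F$ have $L^2$ norm at most $\sqrt{K\delta}$, and
$\int F\le K\delta/\sqrt\tau$. Applying (b) and collecting terms,
\[
\E j\le K\delta\Big(\frac1{\log(1/\tau)}+\frac{C_\tau}N
+\sqrt N\big(\sqrt{K\delta/\tau}+\xi(s)\big)\Big).
\]
Now choose $\tau$, $N$, $\delta$ and $S$, in this order.
\end{proof}

\subsection{Entropy does not travel at the maximal speed}

For a $\Gamma$-invariant probability measure $\mu$ on $X$, an integer $t\ge1$ and
$v>0$, define
\[
\Phi_\mu(t,v)=\int H_\mu\big(\cF_{-vt}(a_tg)\mid\cF_0(g)\big)\,dm(g).
\]
This measures the information that travels to the left faster than $v$.

\begin{prop}\label{prop:flow}
For each $\eta>0$ there is $v\in(0,\lambda)$ such that every $\Gamma$-invariant
probability measure $\mu$ satisfies
$\limsup_{t\to\infty}\Phi_\mu(t,v)/t\le\eta(\lambda-v)$.
\end{prop}

\begin{proof}
First let $\mu$ be ergodic. Take $\delta$ and $S$ from Lemma~\ref{lem:step} with
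$K=40\kappa'\beta$. Put $l=2\lambda S$ and $S'=(3l+1)/\lambda$, and fix
$\eps\le\min(\lambda,\delta/(4S'))$. The parameter $\theta$ is chosen below. The
terms $O(1)$ may depend on all these choices, but not on $\mu$, $t$ or $N$.

Let $N$ be large and even. For $0\le k\le N$, choose $r_k\in[-(2k+1)l,-2kl]$ at which
$\Delta$ is at most its average over this interval. By~\eqref{eq:slope},
\[
\sum_k\Delta(r_k)\le\frac1l\int_{-(2N+1)l}^0\Delta(r)\,dr\le4\kappa'\beta\delta N+O(1).
\]
So $\Delta(r_k)>K\delta$ for at most $N/10+O(1)$ indices. We can therefore choose
$N/2$ indices $k<N$, called \emph{slow}, for which
$\Delta(r_k),\Delta(r_{k+1})\le K\delta$. For $k<N$, define $s_k$ by
\[
(\lambda+\eps)s_k=r_k-r_{k+1}+\delta\one_{\{k\text{ is slow}\}}.
\]
Then $S\le s_k\le S'$. Let $\Omega_0$ be the set of $g$ with $D(a_ug)<\theta$ for
$0\le u\le S'$, and put
\[
H_k(g)=H_\mu\big(\cG_{r_{k+1}}(a_{s_k}g)\mid\cG_{r_k}(g)\big).
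\]
If $k$ is not slow, then $H_k=0$ on $\Omega_0$ by~\eqref{eq:mono}. If $k$ is slow, then
$\int_{\Omega_0}H_k\,dm\le\eta\delta$ by Lemma~\ref{lem:step}.

For arbitrary $g$, inclusion~\eqref{eq:mono} gives
$H_k(g)\le V(g,r_k+Q)-V(g,r_k)$, where $Q=1+\kappa S'$. No point lies in more than
$Q/l+1$ of the intervals $[r_k,r_k+Q]$. Hence, by~\eqref{eq:slope},
\[
\sum_k\int_{\Omega_0^c}H_k\,dm\le(Q/l+1)\,2\beta lN\,m(\Omega_0^c)+O(1).
\]
Choose $\theta$ so large that the first term on the right is at most $\eta\delta N/2$.
Let $t_N=\sum_ks_k$. The triangle inequality for conditional entropy and the
invariance of $m$ give
\[
\int H_\mu\big(\cG_{r_N}(a_{t_N}g)\mid\cG_{r_0}(g)\big)\,dm(g)\le\eta\delta N+O(1).
\]

Put $t_*=(2l+\delta/2)/(\lambda+\eps)\le S'$ and $v=2l/t_*$. Then
\[
(\lambda-v)t_*=\delta/2-\eps t_*\ge\delta/4,
\]
so $0<v<\lambda$. Given $t$, choose $N$ with $Nt_*=t+O(1)$. Then $t_N=t+O(1)$,
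$r_0=O(1)$ and $r_N=-vt+O(1)$. By~\eqref{eq:L} and~\eqref{eq:sandwich}, these bounded
changes, and the replacement of $\cG$ by $\cF$, change the integral by $O(1)$. Thus
\[
\Phi_\mu(t,v)\le4\eta(\lambda-v)t+O(1),
\]
uniformly over ergodic $\mu$.

For general $\mu$, let $\iota$ be the ergodic component of $x$, which is a
$G$-invariant function on $(\Omega_X,m\times\mu)$. Let $\cC$ be generated by $g$ and
$x(-\infty,0]$, and let $T=a_1$. Then $\Phi_\mu(t,v)$ exceeds its average over the
ergodic components by at most $I(\iota;\cC_1\vee\dots\vee\cC_t\mid\cC_0)$. This is
$o(t)$ by Lemma~\ref{lem:zero}, which applies because $L(\alpha(a_1,\cdot))$ is
integrable. Replacing $\eta$ by $\eta/4$ completes the proof.
\end{proof}

\section{Fronts}\label{sec:fronts}

\subsection{Fronts of maximal speed}

A \emph{front} is a pair $p=(x,x')\in X\times X$ with $x[i]=x'[i]$ for $i<0$ and
$x[0]\ne x'[0]$. Fronts form a compact space $Y$, which is nonempty because $X$ is
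infinite. For $\gamma\in\Gamma$, let $-c(\gamma,p)$ be the first position at which
$\gamma x$ and $\gamma x'$ differ. Then $|c(\gamma,p)|\le L(\gamma)$, the formula
\[
\gamma p=(\sigma^{-c(\gamma,p)}\gamma x,\ \sigma^{-c(\gamma,p)}\gamma x')
\]
defines a continuous action on $Y$, and $c$ is a cocycle for this action. The words
$W_k(p)=(x[-k,k],x'[-k,k])$ are windows in the sense of Section~\ref{sec:susp}, and
$W_{2L(\gamma)}(p)$ determines $c(\gamma,p)$.

For $\omega=(g,p)\in\Omega_Y$ and $h\in G$, write $c(h,\omega)=c(\alpha(h,g),p)$. Call
$\nu\in\cM(Y)$ \emph{maximal} if it is invariant under the flow $a_t$ and
$\int c(a_1,\omega)\,d\nu=\lambda$. The maximal measures form a compact convex set.
By the cocycle identity, this set is preserved by the centralizer of the flow.
Since $c(a_t,\omega)\le L(\alpha(a_t,g))$, it follows from~\eqref{eq:kingman} that
\begin{equation}\label{eq:L1}
c(a_t,\cdot)/t\to\lambda\quad\text{in }L^1(\nu)
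\end{equation}
along the integers, for every maximal $\nu$.

\begin{lemma}\label{lem:exists}
Suppose that $\lambda>0$. After possibly reversing the sign of $\ba$ and reflecting
$X$, there is a maximal measure that is invariant under all positive diagonal
matrices in $G$.
\end{lemma}

\begin{proof}
Let $L_+(\gamma)=\max_pc(\gamma,p)$, and let $L_-$ be the same quantity for the
reflection of $X$. By Kingman's theorem, $L_\pm(\alpha(a_t,\cdot))/t$ and
$\rr(\alpha(a_t,\cdot))/t$ converge in $L^1(m)$ to constants $\lambda_\pm$ and
$\lambda_0$, all at most $\lambda$. Since $\alpha(a_t,g)^{-1}=\alpha(a_{-t},a_tg)$, we
can choose the sign of $\ba$ so that $\lambda_0=\lambda$.

The symbol $(\gamma x)[0]$ is determined by $x(-\infty,L_+(\gamma)]$. By compactness
and symmetry, there is $N(\gamma)$ such that it is determined by
$x[-N(\gamma),L_+(\gamma)]$, and also by $x[-L_-(\gamma),N(\gamma)]$. Put
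$L'=\max(L_+,L_-,0)$. If two points agree on $[u,v]$ and $v-u\ge2N(\gamma)$, then their
images under $\gamma$ agree on $[u+L'(\gamma),v-L'(\gamma)]$.

Fix integers $t$ and $N$. Writing $\gamma=\alpha(a_t,g)$, let $f(g)=L'(\gamma)$ if
$N(\gamma)\le N$, and $f(g)=L(\gamma)$ otherwise. Then
\[
\rr(\alpha(a_{kt},g))\le N+\sum_{j<k}f(a_{jt}g),
\]
so $\lambda t\le\int f\,dm$. Letting $N\to\infty$ and then $t\to\infty$ gives
$\lambda\le\max(\lambda_+,\lambda_-,0)$. After reflecting if necessary,
$\lambda_+=\lambda$.

For an integer $T$, let $\nu_T\in\cM(Y)$ be carried by the graph of a measurable map
$g\mapsto p$ for which $c(\alpha(a_T,g),p)=L_+(\alpha(a_T,g))$. By the cocycle identity,
the integral of $c(a_1,\cdot)$ against $\frac1T\int_0^Ta_t\nu_T\,dt$ equals
\[
\frac1T\Big(\int L_+(\alpha(a_T,g))\,dm+O(1)\Big).
\]
So any limit of these averages is maximal. The Markov--Kakutani theorem now gives a
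maximal measure fixed by the positive diagonal group.
\end{proof}

\subsection{Information near a front}

\begin{prop}\label{prop:noinfo}
Suppose that $\lambda>0$ and that $\nu$ is maximal. Let $T$ be an invertible
probability preserving transformation with a factor map $\omega=(g,p)$ onto
$(\Omega_Y,\nu,a_1)$. Let $\cB$ be a $T$-invariant $\sigma$-algebra for which $g$ is
measurable, and let $\zeta$ be a $T$-invariant random variable. Then
\[
I(\zeta;W_k(p)\mid\cB)=o(k).
\]
\end{prop}

\begin{proof}
Fix $\eta>0$ and a sequence of integers $k\to\infty$. For an integrable function
$R\ge0$ on $G/\Gamma$, let $\cC$ be generated by $\cB$ and $W_{R(g)}(p)$, and put
$\cC_j=T^{-j}\cC$. We claim that there are $R$ and $C'$ such that, along a
subsequence,
\begin{equation}\label{eq:trace}
H\Big(W_k(p)\Bigm|\bigvee_{|j|\le C'k}\cC_j\Big)\le3(4+\beta)\eta k+O(1).
\end{equation}
This suffices, because Lemma~\ref{lem:zero} gives
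$I(\zeta;\bigvee_{|j|\le C'k}\cC_j\mid\cB)=o(k)$, and $\eta$ and the sequence are
arbitrary.

Write $p=(x(\omega),x'(\omega))$. We first treat the word $x(\omega)[0,k]$. We have
\begin{equation}\label{eq:move}
x(a_t\omega)=\sigma^{-c(a_t,\omega)}\alpha(a_t,g)x(\omega).
\end{equation}
Let $\nu_j\in\cM(X)$ be the law of $(g,\sigma^jx(\omega))$. Along a subsequence,
$\frac1k\sum_{0\le j<k}\nu_j$ converges. The limit is shift invariant, and it is flow
invariant by~\eqref{eq:move}. By Corollary~\ref{cor:bulk}, it equals $m\times\mu$ for
some $\Gamma$-invariant $\mu$.

Take $v$ from Proposition~\ref{prop:flow}. Using~\eqref{eq:L1}, fix an integer $t$ so
large that $q=\lfloor(\lambda-v)t\rfloor$ satisfies
\[
\Phi_\mu(t,v)\le2\eta q,\qquad 1+\int|c(a_t,\omega)-\lambda t|\,d\nu\le\eta q.
\]
Abbreviate $\gamma=\alpha(a_t,g)$ and $\rho=L(\gamma)$, and let $Q_g(x)$ be the word
$(\gamma x)[-\rho,-vt]$, which may be empty. For an integer $w\ge0$ and
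$\nu'\in\cM(X)$, define
\[
\chi(\nu')=H_{\nu'}\big(Q_g(x)\mid g,\,x[-w,0]\big).
\]
As $w\to\infty$, $\chi(m\times\mu)$ decreases to $\Phi_\mu(t,v)$. Fix $w$ with
$\chi(m\times\mu)\le3\eta q$. The function $\chi$ is concave and upper semicontinuous,
since it is the infimum of the continuous affine functions
$\nu'\mapsto-\int\log P(Q_g(x)\mid g,x[-w,0])\,d\nu'$, over positive probability
kernels $P$ with $\log P$ dominated by an integrable function of $g$. So for large $k$
in the subsequence,
\begin{equation}\label{eq:chi}
\sum_{0\le j<k}\chi(\nu_j)\le4\eta qk.
\end{equation}

Take $R\ge2\rho$, so that $c(a_t,\omega)$ is $\cC$-measurable, and let $j\ge w$. Together,
$\cC$ and $x(\omega)[0,j]$ determine $(\gamma x(\omega))[-\rho,j-\rho]$. If we are also
given $Q_g(\sigma^jx(\omega))$, then we know $(\gamma x(\omega))[-\rho,j-vt]$.
By~\eqref{eq:move}, this gives all but at most $|c(a_t,\omega)-\lambda t|+1$ symbols of
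$x(a_t\omega)[0,j+q]$. Hence
\[
H\big(x(a_t\omega)[0,j+q]\mid\cC,\,x(\omega)[0,j]\big)\le\chi(\nu_j)+\beta\eta q.
\]
Apply this at the times $0,t,2t,\dots$ with $j=j_0,j_0+q,j_0+2q,\dots$, until the word
has length greater than $k$. This takes $N\le k/q+1$ steps. By~\eqref{eq:chi}, we can
choose $j_0\in[w,w+q)$ so that the terms $\chi(\nu_j)$ that occur sum to at most
$4\eta k$. By stationarity,
\[
H\big(x(\omega)[0,k]\mid\cC_{-t}\vee\cC_{-2t}\vee\dots\vee\cC_{-Nt}\big)
\le(4+\beta)\eta k+O(1).
\]

The same argument applies to $x'(\omega)[0,k]$. For the remaining word
$x(\omega)[-k,0]$, reflect $X$ and reverse the flow. Then~\eqref{eq:move} holds with the
cocycle $-c(a_{-t},\omega)=c(a_t,a_{-t}\omega)$, which also satisfies~\eqref{eq:L1}.
Section~\ref{sec:entropy} applies to the reflected shift and to $-\ba$ with the same
$\lambda$. So we get the same bound, now conditioning on future times. Taking the
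largest of the three functions $R$ and adding the three bounds
proves~\eqref{eq:trace}.
\end{proof}

\subsection{The speed vanishes}

\begin{thm}\label{thm:speed}
The speed $\lambda$ is zero.
\end{thm}

\begin{proof}
Suppose that $\lambda>0$, and let $\nu$ be given by Lemma~\ref{lem:exists}.

\smallskip
\emph{Step 1: $\nu$ is invariant under $M$.} Let $u_s=\Id+sE_{ij}$ with $i\ne j$ and
$i,j<n$, and take $(U,\omega)$ as in Lemma~\ref{lem:invariance}. Since $u_s$ commutes
with the flow, the law of $(U,\omega)$ is invariant under
$(U,\omega)\mapsto(U,a_t\omega)$, and the law of $\omega$ is maximal.
Proposition~\ref{prop:noinfo}, with $\zeta=U$ and $\cB$ generated by $g$, verifies the
hypothesis of that lemma. These root subgroups generate $M$.

Let $\cI$ be the $\sigma$-algebra of $M$-invariant sets in $(\Omega_Y,\nu)$. It is
preserved by the flow. It is independent of $g$, because $M$ is ergodic on $G/\Gamma$
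by (b).

\smallskip
\emph{Step 2: the mean position of the front.} We first make the cocycle Lipschitz.
For $\omega=(g,p)$, put
\[
f(\omega)=\max_{\gamma\in\Gamma}\big(c(\gamma,p)-2C_0d(g,\gamma[g])\big).
\]
The term indexed by $\gamma$ is at most $2C_0D(g)-C_0|\gamma|$, and the term indexed by
$\Id$ is $-2C_0D(g)$. So $|f|\le2C_0D(g)$, and only those $\gamma$ with
$|\gamma|\le4D(g)$ matter. In particular, $f$ is determined by $g$ and a window of radius
$O(D(g))$. Reindexing the maximum gives
\[
c(h,\omega)+f(h\omega)=\max_{\gamma\in\Gamma}\big(c(\gamma,p)-2C_0d(hg,\gamma[g])\big).
\]
Hence the cocycle $c^*(h,\omega)=c(h,\omega)+f(h\omega)-f(\omega)$ satisfies
$|c^*(h,\omega)|\le2C_0|h|$.

By (e), there is a real $\varphi\in L^2(\nu)$ with $\E[\varphi\mid\cI]=0$ and
$c^*(h,\cdot)=\varphi-\varphi\circ h$ for $h\in M$. Define
\[
\Theta=f+\varphi\pmod 1.
\]
As $c$ takes integer values, $\Theta$ is $\cI$-measurable.

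The cocycle $c^*(h,\cdot)+\varphi\circ h-\varphi$ vanishes for $h\in M$, and $M$ commutes
with $a_s$. So its value at $a_s$ is $\cI$-measurable, and therefore equals
\[
\tau_s=\E[c^*(a_s,\cdot)\mid\cI].
\]
Using regular conditional probabilities, we can take $s\mapsto\tau_s(\omega)$ to be
Lipschitz for every $\omega$. We have $\tau_0=0$ and $\int\tau_1\,d\nu=\lambda>0$, and for
every $s$,
\begin{equation}\label{eq:phase}
\Theta(a_s\omega)=\Theta(\omega)+\tau_s(\omega)\pmod1\quad\text{almost surely.}
\end{equation}

\smallskip
\emph{Step 3: windows determine $\Theta$ with exponential precision.} Take $\varrho$ and
$\vartheta$ from (e), and set
\[
\Theta_j(\omega)=\int\big(c(h,\omega)+f(h\omega)\big)\,d\varrho^{*j}(h)
=f(\omega)+\varphi(\omega)-\int\varphi(h\omega)\,d\varrho^{*j}(h).
\]
Then $\|f+\varphi-\Theta_j\|_2\le\vartheta^j\|\varphi\|_2$. On the support of
$\varrho^{*j}$ we have $|h|=O(j)$, and $D(hg)\le D(g)+|h|$. So $\Theta_j$ is determined by
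$g$ and the window of radius $C(j+D(g))$, for some integer $C$. Put $k=2Cj$ and
$N=\lfloor\vartheta^{-j/2}\rfloor$. With probability $1-o(1)$, the pair $(g,W_k(p))$
determines $\Theta$ to within $1/N$. Representing $\Theta$ in $[0,1)$, Fano's inequality
gives
\begin{equation}\label{eq:fano}
H\big(\lfloor N\Theta\rfloor\mid g,W_k(p)\big)=o(j).
\end{equation}

\smallskip
\emph{Step 4: an invariant parameter with too much information.} Let $\omega=(g,p)$ have
law $\nu$, and let $s$ be independent and uniform in $[0,1]$. Put
$T(\omega,s)=(a_1\omega,s)$ and $\omega'=a_{-s}\omega$. Let $\cB$ be generated by $g$ and
the $\cI$-measurable functions of $\omega'$. This $\sigma$-algebra is $T$-invariant. For
each fixed $s$, the $\cI$-measurable functions of $\omega'$ are independent of $g$, and
their joint law does not depend on $s$. Thus $s$ is independent of $\cB$.

By~\eqref{eq:phase}, $\Theta(\omega)=\Theta(\omega')+\tau_s(\omega')$. Given $\cB$, this is a
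Lipschitz function of the uniform variable $s$, and with positive probability the
function is not constant. A nonconstant Lipschitz function has nonzero derivative on a
set of positive measure, and maps Lebesgue measure on that set to an absolutely
continuous measure. So there is $\eps_1>0$ such that, with probability at least
$\eps_1$, the conditional law of $\Theta(\omega)$ dominates a measure of mass $\eps_1$
with density at most $1/\eps_1$. By concavity of entropy,
\[
H\big(\lfloor N\Theta(\omega)\rfloor\mid\cB\big)\ge\eps_1^2\log N-O(1).
\]
Since $s$ and $\cB$ determine $\Theta(\omega)$, this and~\eqref{eq:fano} give
\[
I(s;W_k(p)\mid\cB)\ge\eps_1^2\log N-o(j).
\]
Both $\log N$ and $k$ are comparable to $j$, so this contradicts
Proposition~\ref{prop:noinfo}.
\end{proof}

\section{Obstructions to embedding}\label{sec:main}

\begin{thm}\label{thm:main}
Let $(X,\sigma)$ be any subshift, let $n\ge4$, and let $\Gamma'$ be a finite index
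subgroup of $\SL(n,\Z)$. Then every homomorphism $\Gamma'\to\Aut(X)$ has finite image.
\end{thm}

\begin{proof}
We may assume that $X$ is infinite. The induced action of $\Gamma$ is an action by
automorphisms of a finite disjoint union of copies of $X$, which is again a subshift.
So we may also assume that $\Gamma'=\Gamma$. By Theorem~\ref{thm:speed},
$\ell_t/t\to0$ in $L^1(m)$. Choose the sign of $\ba$ so that
$a_t=\diag(T,\dots,T,T^{1-n})$, where $T=e^{t/n}$. Let $\eps>0$ and let $t$ be large.
The positive constants $c_1,c_2,c_3$ below do not depend on $\eps$ or $t$.

Let $\cO$ be a small symmetric neighborhood of $\Id$. By mixing, the set of $g\in\cO$
with $a_tg\in\cO\Gamma$ and $\ell_t(g)\le\eps t$ has measure at least $c_1$. For such a
$g$, write $a_tg=g'\gamma$ with $g'\in\cO$. Then $L(\gamma)\le\eps t+O(1)$. If $g$ and
$g_0$ give the same $\gamma$, then $gg_0^{-1}\in\cO^2\cap a_{-t}\cO^2a_t$, and this set
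has measure $O(T^{-n(n-1)})$. So we obtain at least $c_2T^{n(n-1)}$ distinct elements
$\gamma=g'^{-1}a_tg$ of $\Gamma$. If $\cO$ is small enough, they all satisfy
\begin{equation}\label{eq:shape}
\big\|T^{-1}\gamma-\diag(1,\dots,1,0)\big\|\le1/10.
\end{equation}

Such a $\gamma$ is determined by its first $n-1$ columns. Indeed, two possible last
columns differ by an integer combination of the other columns.
By~\eqref{eq:shape}, their difference has norm at most $T/5$, while a nonzero
combination has norm at least $9T/10$. There are $O(T^{n(n-2)})$ possibilities for the
first $n-2$ columns. So we can fix these columns $v_1,\dots,v_{n-2}$ in such a way that
the set $A\subset\Z^n\cap[-2T,2T]^n$ of possible $(n-1)$st columns has at least
$c_3T^n$ elements.

Define a homomorphism $u\colon\Z^n\to\Gamma$ by
\[
u(v)y=y+\det(v_1,\dots,v_{n-2},v,y)\,v_1.
\]
If $v\in A$ is the $(n-1)$st column of the corresponding $\gamma$, then
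$u(v)=\gamma(\Id+E_{1n})\gamma^{-1}$. Hence $L(u(v))\le3\eps t$ for $v\in A$. Let $e_n$
be the last standard basis vector. By~\eqref{eq:shape}, it is not in the span of
$v_1,\dots,v_{n-2}$, so $u(e_n)$ is a nontrivial unipotent matrix.

Fix an integer $K>7^n/c_3$ and let $1\le j\le T/K$. The sets $A+ije_n$, $0\le i\le K$,
lie in $[-3T,3T]^n$, so two of them intersect. Thus $ije_n\in A-A$ for some
$1\le i\le K$. It follows that $\phi=u(e_n)^{K!}$ satisfies
\[
L(\phi^j)\le6K!\,\eps t\quad\text{for }0\le j\le e^{t/n}/K.
\]
Choose $\eps$ with $12K!\,\eps\log|\Sigma|<1/n$. For large $t$, Lemma~\ref{lem:MH} shows
that $\phi$ acts on $X$ with finite order. Since $\phi$ has infinite order in $\Gamma$,
the kernel of the action is infinite. By (f), it has finite index.
\end{proof}

As in~\cite{CFKP}, a group is \emph{almost simple} if each of its normal subgroups is
finite or of finite index.

\begin{cor}\label{cor:main}
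Suppose that $\Lambda$ contains a copy of a finite index subgroup of $\SL(4,\Z)$. Then
$\Lambda$ does not embed in $\Aut(X)$ for any subshift $X$. If $\Lambda$ is almost simple,
then every homomorphism $\Lambda\to\Aut(X)$ has finite image.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, the kernel of any such homomorphism is infinite.
\end{proof}

By the normal subgroup theorem~\cite{Mar}, the second conclusion applies, for $n\ge4$,
to ${\rm Sp}(2n,\Z)$, to $\SL(n,\Z[1/p])$, and to $\SL_n$ over the ring of integers of
any number field.

\begin{remark}
Higher rank and property (T) are not enough by themselves. The group
$\SL(n,\mathbb F_p[t])$ acts faithfully on the full shift $(\mathbb F_p^n)^\Z$, with $t$
acting as the shift, and there entropy does travel at the maximal speed. Our proof uses
the connectedness of $\SL(n,\R)$ in Lemma~\ref{lem:step}, where $\delta$ is arbitrarily
small, and in Step~4 of Theorem~\ref{thm:speed}, where time varies continuously.
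\end{remark}

\section{Open questions}

\begin{question}
Does $\SL(3,\Z)$ embed in the automorphism group of some subshift?
\end{question}

For $n=3$ the group $M$ is $\SL(2,\R)$, which does not have property (T). We then lose
both the function $\varphi$ and the exponential rate in Steps~2 and~3 of
Theorem~\ref{thm:speed}, and we have not found a substitute.

\begin{question}
Does every action of an irreducible higher rank lattice in a connected semisimple Lie
group with finite center, by automorphisms of a subshift, factor through a finite
group?
\end{question}

\begin{question}
Does $\Z^2\rtimes\SL(2,\Z)$ or $\SL(2,\Z[1/p])$ embed in the automorphism group of some
subshift?
\end{question}

Both of these last groups contain exponentially distorted elements, so
by~\cite{CFKP} such a subshift would have positive entropy.

\end{document}
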